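# Counting spanning trees below the $n^{3/2}$ barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We approximate the number of spanning trees of a graph with $n$ vertices and $m$ edges to within a factor $1\pm\varepsilon$ in time $\tilde O((mn/\varepsilon)^{2/3})$. For sparse graphs and fixed $\varepsilon$ this is $\tilde O(n^{4/3})$, whereas the best previous bound was $\tilde O(m+n^{3/2})$. With fast matrix multiplication we also obtain time $\tilde O(n^{3/2-\delta/33})$ whenever $m\le n^{3/2-\delta}$. Hence the term $n^{3/2}$ is not optimal at any density where it polynomially exceeds the input size. The algorithm estimates quadratic forms of a resolvent from pairs of independent random walks. It relies on a new sampler that finds the endpoint of a walk in time nearly proportional to the number of distinct vertices the walk visits.

## 1. Introduction

Let $(V,E,w)$ be a connected simple graph with $n\ge2$ vertices, $m$ edges and weights in $[1,U]$. Let $\tau$ be the sum, over spanning trees, of the product of their edge weights. Given $0<\varepsilon\le 1/2$, we want $\tau$ to within a factor $1\pm\varepsilon$. By the matrix-tree theorem, this is the problem of approximating the determinant of a Laplacian minor. Throughout, $\tilde O$ hides powers of $\log(nU/\varepsilon)$.

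The previously known running times are as follows.

| Source | Time |
|---|---|
| Durfee, Peebles, Peng, Rao [5] | $\tilde O(n^2\varepsilon^{-2})$ |
| Chu, Gao, Peng, Sachdeva, Sawlani, Wang [2] | $m^{1+o(1)}+n^{15/8+o(1)}\varepsilon^{-7/4}$ |
| Liu, Peng, Yang [8] | $\tilde O(m^{3/2}\varepsilon^{-1})$ |
| $\ell_1$-regularized resistances, September 2026 [15] | $\tilde O(m+n^{3/2})$ for fixed $\varepsilon$ |

The exponent $3/2$ is a natural barrier. The determinant-preserving sampling of [5] needs about $n^{3/2}$ edges already for the complete graph, and the quite different method of [8] stops at the same exponent. To our knowledge, it was open whether $3/2$ can be beaten, even for graphs of bounded degree. We show that it can be beaten at every density polynomially below $n^{3/2}$.

**Theorem 1.** There is a randomized algorithm that, with high probability, computes $\log\tau$ to additive error $\varepsilon/2$ in time $\tilde O(\mathcal T(\varepsilon))$, where
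$$
\mathcal T(\varepsilon)=\min\Big\{(mn/\varepsilon)^{2/3},\ \ m+m^{1/33}\big(n^{3/2}/\varepsilon\big)^{32/33}\Big\}.
$$

The first bound is $O(m^{4/3}\varepsilon^{-2/3})$ and does not use fast matrix multiplication. For fixed $\varepsilon$, the second is never worse than $\tilde O(m+n^{3/2})$, and it is polynomially better when $m\le n^{3/2-\delta}$. We have not optimized the constant $1/33$. We prove no lower bound, and nearly linear time remains open.

**The idea.** Zhang, Parasnis and Amin [14] study pricing in network games. They write a welfare kernel as a weighted sum of squared Katz–Bonacich centralities and estimate it without bias from two independent killed random walks. They reduce the variance by treating the walks of length zero exactly.

We apply this scheme to determinants. The quantity $\log\tau$ is determined by an integral of return probabilities of killed walks. For each vertex we treat exactly all walks that stay in a region of average size about $K$. The remainder is a quadratic form, which telescopes into weighted sums of products of two centralities. Two independent batches of $K$ walks estimate it with variance about $K^{-3}$. The errors at different vertices are independent, so $K\approx n^{1/3}$ suffices.

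Several other ingredients have precedents. Collision counting for walks appears in [6], and the combination of local computation with walks in [9]. Shortcutting walks with Laplacian solves comes from [7, 10], and random terminal sets from [4]. Lemma 2 is the heavy-hitter method of [3]. The split between direct and fast multiplication in Lemma 7 follows [1].

## 2. Preliminaries

Put $Z=nU/\varepsilon$ and $\ell=\lceil C\log Z\rceil$ for a large constant $C$. A quantity is *negligible* if it is at most $Z^{-c}$, where $c$ can be made as large as we wish by increasing $C$. Bounds on expected time and expected error are understood to hold after discarding an event of negligible probability.

A matrix is *SDDM* if it is symmetric, with nonpositive off-diagonal entries and positive row sums. Its inverse is entrywise nonnegative. We use three published results. In our applications, all weights and row sums lie between $Z^{-O(1)}$ and $Z^{O(1)}$.

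* An SDDM system with $q$ nonzero entries can be solved to negligible error in time $\tilde O(q)$ [12].
* In time $\tilde O(m)$ one can estimate $n$ prescribed effective resistances within a factor 2. In the same time one can find a Laplacian $\tilde L$ with $\tilde O(n)$ edges and $L\preceq\tilde L\preceq 2L$, for a given Laplacian $L$ [11].
* Two $K\times K$ matrices can be multiplied with $O(K^{19/8})$ operations [13].

We treat linear solves as exact when they define a sampling distribution or an estimator. Section 8 justifies this.

### Killed walks

Let $L$ be the Laplacian and $d(x)$ the weighted degree. For $\kappa:V\to(0,\infty)$ put
$$M=L+\operatorname{diag}\kappa,\qquad G=M^{-1}.$$
At $x$, the *$\kappa$-walk* dies with probability $\kappa(x)/(d(x)+\kappa(x))$ and moves to $y$ with probability $w_{xy}/(d(x)+\kappa(x))$. Death at $x$ is a move to an absorbing state $x^\dagger\notin V$.

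For $S\subseteq V$, let $G_S$ be the inverse of $M[S,S]$, extended by zeros. Consider the walk from $x$, up to and including its first step out of $S$. It makes the step $y\to y'$ an expected $G_S(x,y)w_{yy'}$ times, and it dies at $y$ with probability $G_S(x,y)\kappa(y)$. So one solve gives its exit distribution, in time nearly linear in the number of edges touching $S$.

The probability that this walk visits $u\in S$ is $h^S_u(x)=G_S(x,u)/G_S(u,u)$. The expected number of distinct vertices of $S$ that it visits is
$$D_S(x)=\sum_{u\in S}h_u^S(x).$$
Both quantities vanish for $x\notin S$. We omit $S$ from the notation when $S=V$.

Increasing $\kappa$ only truncates the walk, so it decreases $D_S$. It also decreases $G$ entrywise, by the resolvent identity.

We need the following *maximum principle*: if $\nu\ge0$ is nonzero, then $f=G\nu$ attains its maximum on the support of $\nu$. Indeed, at a maximum point $x$ we have $\nu(x)=(Mf)(x)\ge\kappa(x)f(x)>0$.

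**Lemma 2.** Let $A$ be a nonnegative $V\times B$ matrix, with $B\subseteq V$ and row sums at most $\sigma\ge\theta$. Suppose that products of $A$ with 0/1 vectors can be computed in time $\tilde O(m)$, with entrywise error less than $\theta/4$. Then in time $\tilde O(m\sigma/\theta)$ we can find sets $H_u$, $u\in B$, such that each vertex lies in $\tilde O(\sigma/\theta)$ of them and, except with negligible probability,
$$H_u\supseteq\{y:A(y,u)>\theta\}\quad\text{for all }u.$$

*Proof.* Hash $B$ at random into $\lceil16\sigma/\theta\rceil$ buckets. For each bucket and each bit position, multiply $A$ by the indicator of the bucket's members whose names have that bit set. For each row $y$ and each bucket, form a name by comparing these values with $\theta/2$. If it is the name of some $u\in B$, put $y$ in $H_u$.

Suppose $A(y,u)>\theta$. By Markov's inequality, with probability at least $3/4$ the other members of $u$'s bucket contribute at most $\theta/4$ to row $y$. In that case the name formed is $u$. Repeat the procedure $\ell$ times. ∎

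**Lemma 3.** Suppose $S$ contains each vertex independently with probability at most $e^{-b}$. Then, except with negligible probability, $D_S(x)\le2\ell/b$ for all $x$.

*Proof.* Fix a trajectory from $x$, and let $k$ count the distinct vertices it visits before leaving $S$. The event $k\ge r$ requires its first $r$ distinct vertices to lie in $S$, so it has probability at most $e^{-br}$. Hence $\mathbb E e^{bk/2}\le2$. Averaging over trajectories and using Jensen's inequality gives $\mathbb E e^{bD_S(x)/2}\le2$. Now apply Markov's inequality and a union bound. ∎

## 3. Sampling a walk in time proportional to its range

A walk may take far more steps than it visits distinct vertices. The next theorem removes this cost.

**Theorem 4.** Given $\kappa$ and a list of vertices $y_1,\dots,y_q$, we can sample the death sites of independent $\kappa$-walks from these vertices in expected time $\tilde O\big(m+\sum_iD(y_i)\big)$.

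*Proof.* We assign to each vertex $u$ a set $H_u\ni u$, and precompute the exit distribution $\pi_u$ from $H_u$ of the walk started at $u$. The *jump chain* moves from $u$ to a fresh sample of $\pi_u$, until it is absorbed. By the strong Markov property, it is distributed as a subsequence of the walk with the same final state. So the output is exact for any choice of the sets. It remains to choose them so that there are few jumps.

**Construction.** Put $\theta=\ell^{-4}$ and $b_0=0$, and define
$$c_j=\min\{1,\max\{b_j,1/n\}\},\qquad p_j=c_j\ell^{-3},\qquad b_{j+1}=b_j+p_j.$$
Let $J$ be the first index with $b_J\ge\ell$. Then $J=O(\ell^4)$.

Start with $S_0=V$. Put each vertex of $S_j$ into $R_j$ independently with probability $p_j$, and set $S_{j+1}=S_j\setminus R_j$. A vertex lies in $S_j$ with probability at most $e^{-b_j}$. Thus, except with negligible probability, $S_J=\emptyset$ and
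$$
\max_xD_{S_j}(x)\le\Lambda_j:=2\ell/c_j \tag{1}
$$
for all $j$. This follows from Lemma 3 when $b_j\ge1/n$, and is trivial otherwise. Note that $p_j\Lambda_j=2\ell^{-2}$.

Given an $S_j$ satisfying (1), the sum $\sum_{u\in R_j}h_u^{S_j}(y)$ consists of independent $[0,1]$ variables with total mean at most 1. So it is at most $\ell$ for all $y$, except with negligible probability.

The number $G_{S_j}(u,u)$ is an effective resistance between $u$ and a ground vertex. We can therefore compute estimates $r_u\in[G_{S_j}(u,u)/2,\,G_{S_j}(u,u)]$. Apply Lemma 2 to $A(y,u)=G_{S_j}(y,u)/r_u$ for $u\in R_j$, with $\sigma=2\ell$. Intersect each resulting set with $S_j$ and add $u$ to it. This gives sets with $u\in H_u\subseteq S_j$ such that, except with negligible probability,
$$
h_u^{S_j}(y)\le\theta\qquad\text{for all }u\in R_j\text{ and }y\notin H_u. \tag{2}
$$
If $S_J\neq\emptyset$, put $H_u=\{u\}$ for $u\in S_J$. Each vertex lies in $\tilde O(1)$ sets, so all preprocessing takes time $\tilde O(m)$.

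**A potential.** Fix a starting vertex $y$. A *sojourn* in $S_j$ is a maximal run of consecutive states of the jump chain in $S_j$. Given all the sets $H_u$, let $\nu_j(x)$ be the expected number of such sojourns that begin at $x$. Let $n_j$ be the expected number of jumps made from $V\setminus S_j$. Define
$$\Phi_j=n_j+\sum_x\nu_j(x)D_{S_j}(x).$$
Then $\Phi_0=D(y)$. If $S_J=\emptyset$, then $\Phi_J$ is the expected total number of jumps.

Every $u\in S_j$ has $H_u\subseteq S_j$, so a sojourn has the same exit distribution from $S_j$ as the walk. Hence $n_j$ and $\nu_j$ are determined by the random choices made before level $j$.

Condition on those choices and assume (1) at level $j$. Write $S,p,\Lambda$ for $S_j,p_j,\Lambda_j$, and $S'$ for $S_{j+1}$. Let $N(x,u)$ be the expected number of jumps from $u$ during a sojourn in $S$ begun at $x$. A sojourn in $S'$ begins either at the start of a sojourn in $S$ or just after a jump from $R_j$. Therefore
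$$
\Phi_{j+1}=n_j+\sum_x\nu_j(x)\Big[D_{S'}(x)+\sum_{u\in R_j}N(x,u)\big(1+D_{S'}(\pi_u)\big)\Big], \tag{3}
$$
where $D_{S'}(\pi_u)$ is the average of $D_{S'}$ under $\pi_u$. We show that the decrease in the first term of the bracket pays for the second term, up to a small error.

**The first term.** Let $k$ count the distinct vertices visited by the walk before it leaves $S$, and put $Q(x)=\mathbb E_x\binom{k+1}2$. Count pairs and triples of visited vertices, with repetition, in order of first visit. The strong Markov property gives
$$
Q(x)\le\Lambda D_S(x),\qquad \mathbb E_x\tbinom{k+2}3\le\Lambda^2D_S(x). \tag{4}
$$
The $r$-th distinct vertex counts towards $D_{S'}$ exactly when the first $r$ distinct vertices all avoid $R_j$. Since $(1-p)^r\le1-pr+p^2\binom r2$, we get
$$
\mathbb E_{R_j}D_{S'}(x)=\mathbb E_x\sum_{r=1}^k(1-p)^r\le D_S(x)-pQ(x)+p^2\Lambda^2D_S(x). \tag{5}
$$

**The second term.** For the walk from $u$, stopped on leaving $S$, let $\lambda_u$ be the expected number of distinct vertices of $S$ visited strictly after its last visit to $u$. Ordering the visited vertices by their *last* visits gives
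$$
\sum_{u\in S}h_u^S(x)(1+\lambda_u)=\mathbb E_x(1+2+\dots+k)=Q(x). \tag{6}
$$

Assume (2) at level $j$. After exiting $H_u$, the walk returns to $u$ before leaving $S$ with probability at most $\theta$. So $N(x,u)\le h^S_u(x)/(1-\theta)$.

If there is no such return, every vertex visited from the exit time on is visited after the last visit to $u$. By (4) and Cauchy–Schwarz, the event of a return contributes at most $(\theta\,\mathbb E_uk^2)^{1/2}\le\sqrt{2\theta}\Lambda$ to the expected number of these vertices. Thus
$$D_{S'}(\pi_u)\le D_S(\pi_u)\le\lambda_u+\sqrt{2\theta}\Lambda .$$
These upper bounds do not depend on $R_j$ or on the sets $H_u$. By (6), the expectation of the second term, restricted to the event (2), is at most
$$
\frac p{1-\theta}\big(Q(x)+\sqrt{2\theta}\Lambda D_S(x)\big). \tag{7}
$$

**Conclusion.** Add (5) and (7). The terms $pQ(x)$ cancel up to $2\theta pQ(x)$. Using (4), the sum is at most
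$$D_S(x)\big(1+p^2\Lambda^2+2\theta p\Lambda+2\sqrt{2\theta}\,p\Lambda\big)\le(1+14\ell^{-4})D_S(x).$$
Let $I_j$ be the indicator that (1) and (2) hold at all levels before $j$. We have shown that
$$\mathbb E[I_{j+1}\Phi_{j+1}]\le(1+14\ell^{-4})\,\mathbb E[I_j\Phi_j].$$
Since $J=O(\ell^4)$, it follows that $\mathbb E[I_J\Phi_J]=O(D(y))$. Each jump takes time $\tilde O(1)$. ∎

## 4. The two-walk estimator

In Sections 4–6 we are given $\kappa$, a set $B\subseteq V$ on which $\kappa$ has a constant value $t$, and a number $\Lambda$ such that
$$
\max_xD(x)\le\Lambda,\qquad |B|\Lambda\le40\ell^2n. \tag{8}
$$
For $v\in B$ put $\varphi_v=tGe_v$ and $\alpha_v=\sum_y\varphi_v(y)$. Then $\varphi_v(y)$ is the probability that the walk from $y$ dies at $v$. Hence
$$
\sum_{v\in B}\varphi_v(y)\le1,\qquad\sum_{v\in B}\alpha_v\le n. \tag{9}
$$
Our goal is to estimate
$$T(\kappa,B)=\sum_{v\in B}\varphi_v(v)$$
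with mean squared error at most $\eta^2$, where $Z^{-O(1)}\le\eta\le1/2$.

A *region* for $v$ is a set $H\subseteq V$, together with a possibly empty set of *omitted* edges having both ends in $H$. Let $A$ be $M[H,H]$ with the off-diagonal entries of omitted edges replaced by zero. This matrix is SDDM. Put
$$z=A^{-1}(e_v|_H),\qquad \mu=e_v-Mz,$$
where $z$ is extended by zeros.

If $v\notin H$, then $z=0$ and $\mu=e_v$. Otherwise $\mu(y)$ is the sum of $z(x)w_{xy}$ over the *exit steps* $(x,y)$. These are the steps with $x\in H$ for which $y\notin H$ or $xy$ is omitted. In both cases $\mu\ge0$, and its total mass is $|\mu|=1-\kappa^\top z\le1$. A *draw from $\mu$* returns $y$ with probability $\mu(y)$, and a dummy symbol $\bot$ with the remaining probability.

We have $Ge_v=z+G\mu$. Using the symmetry of $G$, we obtain
$$
\varphi_v=tz+tG\mu,\qquad \varphi_v(v)=tz(v)+t\mu^\top z+t\mu^\top G\mu. \tag{10}
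$$

**Definition.** Let $s\ge1$. A *$(\theta,s)$-family* consists of a region $H_v$ for each $v\in B$, the corresponding vectors $z_v$, and a procedure that draws from each $\mu_v$ in expected time $\tilde O(\Lambda)$. It must satisfy:

* (a) $\varphi_v\le\theta$ outside $H_v$;
* (b) $\varphi_v\le s\theta$ at both ends of each edge omitted for $v$;
* (c) the masses $\rho_v=\mu_v(H_v)$ satisfy $\sum_v\rho_v\le32|B|/s^2$.

If no edges are omitted, then $\rho_v=0$, and (b) and (c) hold for every $s$. This case suffices for the first bound of Theorem 1.

**Lemma 5.** Given a $(\theta,s)$-family and an integer $N\ge1$, we can estimate $T(\kappa,B)$ in expected time $\tilde O(m+nN)$, with bias at most $\eta/2$ and variance
$$
O(\ell)\Big(\frac{|B|\theta^2}N+\frac{ns\theta}{N^2}\Big). \tag{11}
$$

*Proof.* Fix $v$ and drop it from the notation for $z,\mu,\rho,H$. Split $\mu=\mu^{\rm in}+\mu^{\rm out}$ into its parts inside and outside $H$. By (10), $tG\mu\le\varphi_v$. Conditions (a) and (b) and the maximum principle therefore give, at every vertex,
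$$
tG\mu^{\rm out}\le\theta,\qquad tG\mu\le s\theta. \tag{12}
$$

Consider the three terms of $\varphi_v(v)$ in (10). The first is known. We estimate the second by averaging $tz$ over $N$ draws from $\mu$, with $z(\bot)=0$. Since $tz\le\varphi_v$ and $z$ vanishes outside $H$, the variance is at most $s^2\theta^2\rho/N$.

For the third term, put $\kappa_i=2^i\kappa$ and $G_i=(L+\operatorname{diag}\kappa_i)^{-1}$. The resolvent identity gives
$$G_i-G_{i+1}=G_i\operatorname{diag}(\kappa_i)G_{i+1}.$$
Choose $R=O(\ell)$ with $t/(2^R\min\kappa)\le\eta/(2n)$. Then
$$t\mu^\top G\mu=\sum_{i<R}t\mu^\top(G_i-G_{i+1})\mu$$
up to an error of at most $\eta/(2n)$. This is the only source of bias.

Fix $i<R$. Draw a vertex from $\mu$, run the $\kappa_i$-walk from it, and let $Y$ be the death site. Set $Y=\bot$ if the draw is $\bot$. Then
$$\Pr(Y=u)=p_i(u):=\kappa_i(u)(G_i\mu)(u).$$
Generate $Y'$ independently in the same way, using $\kappa_{i+1}$. Let $g(Y,Y')=t/\kappa_{i+1}(Y)$ if $Y=Y'\neq\bot$, and let $g=0$ otherwise. Then $\mathbb Eg=t\mu^\top(G_i-G_{i+1})\mu$.

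Take $N$ independent copies of each of $Y$ and $Y'$, and average $g$ over all $N^2$ pairs. After sorting, the averaging takes time $\tilde O(N)$. Pairs that share no sample are independent, so the variance is at most
$$\frac{\mathbb E[\mathbb E(g\mid Y)^2]+\mathbb E[\mathbb E(g\mid Y')^2]}N+\frac{\mathbb Eg^2}{N^2}.$$

Put $\psi_i=tG_i\mu$, and define $\psi_i^{\rm in}$ and $\psi_i^{\rm out}$ likewise. Then
$$\mathbb E(g\mid Y=u)=\psi_{i+1}(u),\qquad \mathbb E(g\mid Y'=u)=\psi_i(u)/2.$$
Since $G_i\le G$ entrywise, (12) gives $\psi_i^2\le2\theta^2+2s\theta\,\psi_i^{\rm in}$ for all $i$. Moreover,
$$\sum_up_i(u)\psi^{\rm in}_{i+1}(u)=\tfrac12\sum_up_{i+1}(u)\psi_i^{\rm in}(u)=t\mu^\top(G_i-G_{i+1})\mu^{\rm in}\le s\theta\rho.$$
So the first numerator is at most $3\theta^2(1+s^2\rho)$. For the second, use $\psi_i\le\min\{s\theta,\varphi_v\}$ to get
$$\mathbb Eg^2=\tfrac12\sum_u\psi_i(u)\psi_{i+1}(u)\le s\theta\alpha_v.$$

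We use independent samples for all $v$ and $i$. Summing the variances with (c) and (9) gives (11). There are $O(\ell)$ batches of at most $|B|N$ walks each. By Theorem 4 and (8), they cost $\tilde O(m+|B|N\Lambda)=\tilde O(m+nN)$. ∎

## 5. Constructing the regions

**Lemma 6.** For $\theta\le1$, a $(\theta,1)$-family with no omitted edges can be built in time $\tilde O(m/\theta)$.

*Proof.* Apply Lemma 2 to $A(y,v)=\varphi_v(y)$ with $\sigma=1$. This gives (a). Each vertex lies in $\tilde O(1/\theta)$ sets, so the numbers of edges touching the sets $H_v$ sum to $\tilde O(m/\theta)$. Solve for each $z_v$ and tabulate $\mu_v$. ∎

The next lemma is needed only for the second bound of Theorem 1. If $\alpha_v\le\Lambda$, we can take regions of size $O(\Lambda/\theta)$. Inspecting all pairs in all regions would then cost $\tilde O(n\Lambda/\theta^2)$. We save a factor $s$ by handling widely shared edges with matrix multiplication and omitting most of the others.

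**Lemma 7.** Suppose $\alpha_v\le\Lambda$ for all $v\in B$. Let $s\ge2$ and $K=1/\theta\ge s^{16}$. Then a $(\theta,s)$-family can be built in expected time $\tilde O(m+n\Lambda K^2/s)$.

*Proof.* **Step 1: the sets.** Run $\lceil96\ell K\rceil$ walks from every vertex. By Theorem 4 this costs $\tilde O(m+n\Lambda K)$. Let $X_v(\lambda)$ be the set of $y$ such that at least a fraction $\lambda/2$ of the walks from $y$ die at $v$. For $\lambda\in\{\theta/8,\theta,s\theta\}$, Chernoff bounds give, except with negligible probability,
$$\{\varphi_v\ge\lambda\}\subseteq X_v(\lambda)\subseteq\{\varphi_v\ge\lambda/4\}.$$
Put $H_v=X_v(\theta)$ and $H_v^+=X_v(\theta/8)$. Then (a) holds. Each $H_v^+$ has at most $\Delta:=32\Lambda K$ vertices. By (9), each vertex lies in at most $32K$ of these sets.

The *core* $C_v\subseteq H_v$ consists of $X_v(s\theta)$ and of those vertices of $H_v$ that lie in at most $K/s$ of the sets $H_{v'}$. Each vertex lies in at most $5K/s$ cores. So we can list the edges between $C_v$ and $H_v$, for all $v$, in time $\tilde O(n\Delta K/s)=\tilde O(n\Lambda K^2/s)$.

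**Step 2: the omitted edges.** Put $r=K/s^4$. Make each $v\in B$ a *pivot* independently with probability $\min\{1,\ell/r\}$. Call an edge *marked* if both its ends lie in $H_p^+$ for some pivot $p$, and assign it to one such pivot. This takes time $\tilde O(\Delta^2)$ per pivot. Except with negligible probability, each unmarked edge lies inside fewer than $r$ of the sets $H_v^+$.

For $v$, we omit the unmarked edges with both ends in $H_v\setminus C_v$. We never list these edges, but membership can be tested in time $\tilde O(1)$. Condition (b) holds by the definition of the core.

To prove (c), sum the equation $M\varphi_v=te_v$ over the set $X=\{\varphi_v\ge\theta/4\}$. This gives
$$\sum_{x\in X,\ y\notin X}w_{xy}\big(\varphi_v(x)-\varphi_v(y)\big)\le t.$$
Every term is nonnegative, and the difference is at least $\theta/8$ when $x\in H_v$ and $y\notin H_v^+$. So the edges between $H_v$ and $V\setminus H_v^+$ have total weight at most $8tK$.

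Let $E'$ be the set of edges omitted for at least one $v$. Each end of an edge in $E'$ lies in more than $K/s$ sets $H_{v'}$. The edge therefore joins $H_{v'}$ to $V\setminus H_{v'}^+$ for at least $K/s-r\ge K/(2s)$ choices of $v'$. Double counting gives $w(E')\le16st|B|$.

Each edge is omitted for at most $r$ vertices $v$. When it is omitted for $v$, we have $z_v\le s\theta/t$ at its ends. Hence
$$\sum_v\rho_v\le\frac{2s\theta}t\,r\,w(E')\le\frac{32|B|}{s^2}.$$

**Step 3: multiplying by the marked edges.** Let $W$ be the weighted adjacency matrix of the marked edges. Given vectors $\zeta_v$ supported on $H_v$, we compute all the restrictions $(W\zeta_v)|_{H_v}$, one pivot at a time.

For a pivot $p$, put $j_v=|H_v\cap H_p^+|$. Then $\sum_vj_v\le32K\Delta$. The intersections can be listed in time $\tilde O(K\Delta)$, using for each vertex the list of sets that contain it. We treat the edges assigned to $p$ as follows.

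* For those $v$ with $j_v\le\Delta/s^5$, multiply directly. The cost is $O(\sum j_v^2)=O(K\Delta^2/s^5)$.
* At most $32Ks^5$ vertices $v$ remain. Handle them together as one product of a $\Delta\times\Delta$ matrix with a $\Delta\times32Ks^5$ matrix. Using blocks of side $\lceil K\rceil$, this costs $O((\Delta/K)^2s^5K^{19/8})$. Since $K^{5/8}\ge s^{10}$, this is also $O(K\Delta^2/s^5)$.

The expected number of pivots is at most $\ell|B|s^4/K$. So the total expected cost, including the marking in Step 2, is $\tilde O(|B|\Delta^2/s)=\tilde O(n\Lambda K^2/s)$.

**Step 4: solving for $z_v$.** Let $L'$ be the Laplacian of the marked edges. The matrix of the region for $v$ is
$$A_v=L'[H_v,H_v]+F_v.$$
Here $F_v$ is an explicit SDDM matrix, whose off-diagonal entries come from the unmarked edges listed in Step 1.

Compute one sparsifier $\tilde L'$ of $L'$, and put $P_v=\tilde L'[H_v,H_v]+F_v$. Then $P_v$ is SDDM and $A_v\preceq P_v\preceq2A_v$. The matrices $P_v$ can be written down in total time $\tilde O(nK+n\Lambda K^2/s)$.

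The iteration
$$\zeta_v\leftarrow\zeta_v+P_v^{-1}(e_v|_{H_v}-A_v\zeta_v)$$
at least halves the error in the $A_v$-norm. Run it $O(\ell)$ times, for all $v$ in parallel, using Step 3 to apply the matrices $A_v$.

**Step 5: drawing from $\mu_v$.** This is trivial if $v\notin H_v$, so assume $v\in H_v$. Call a step $(x,y)$ *major* if $xy$ is among the $\lceil2\Lambda\rceil$ heaviest edges at $x$, and *minor* otherwise. We claim that
$$
\sum_{(x,y)\text{ minor}}G(v,x)w_{xy}\le2\Lambda. \tag{13}
$$

For each $x$, at most $2\Lambda$ vertices $y$ have $h_y(x)>1/2$. So the minor steps from $x$ weigh no more in total than the steps $(x,y)$ with $h_y(x)\le1/2$. Now fix $y$. Splitting the walk at its first visit to $y$ gives
$$G(v,x)=G_{V\setminus\{y\}}(v,x)+h_y(v)G(y,y)h_y(x).$$
For the first part, $\sum_xG_{V\setminus\{y\}}(v,x)w_{xy}\le h_y(v)$. For the second,
$$\sum_{x:\,h_y(x)\le1/2}w_{xy}h_y(x)\le\sum_xw_{xy}(1-h_y(x))\le(Mh_y)(y)=\frac1{G(y,y)}.$$
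So the steps into $y$ with $h_y(x)\le1/2$ contribute at most $2h_y(v)$. Summing over $y$ proves (13).

Sort all adjacency lists by weight once, and store prefix sums. For each $v$, list its major exit steps. The listing costs $\tilde O(|B|\Delta\Lambda)=\tilde O(n\Lambda K)$ in total.

Give weight $z_v(x)w_{xy}$ to every major exit step and to every minor step $(x,y)$ with $x\in H_v$. We can sample from these weights in time $\tilde O(1)$. By (13) and $z_v\le Ge_v$, their total is at most $1+2\Lambda$.

To draw from $\mu_v$, return $\bot$ with probability $\kappa^\top z_v=1-|\mu_v|$. Otherwise sample steps until an exit step $(x,y)$ appears, and return $y$. The exit steps have total weight $|\mu_v|$, so the unconditional expected number of trials is at most $1+2\Lambda$. ∎

## 6. Choosing the parameters

**Proposition 8.** Under (8), $T(\kappa,B)$ can be estimated with mean squared error at most $\eta^2$ in expected time $\tilde O(\mathcal T(\eta))$.

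*Proof.* In both cases below we apply Lemma 5 with $N=\lceil\ell^4N_1\rceil$. It suffices to make the variance at most $\eta^2/2$.

*First bound.* Use Lemma 6 with
$$\theta=(m\eta^2/n^2)^{1/3},\qquad N_1=m/(n\theta).$$
Then $n\theta^2/N_1=\eta^2$ and $n\theta/N_1^2=\eta^2n/m\le2\eta^2$. So (11) is at most $\eta^2/2$. The time is $\tilde O(m/\theta)=\tilde O((mn/\eta)^{2/3})$.

*Second bound.* Since $\alpha_v=t(G\mathbf 1)(v)$, one solve gives estimates $\hat\alpha_v\in[\alpha_v,\alpha_v+1]$. Partition $B$ according to the least $i\ge0$ with $\hat\alpha_v\le2^i\Lambda$. There are $O(\ell)$ classes. By (9), class $i$ satisfies (8) with $2^i\Lambda$ in place of $\Lambda$. We treat the classes separately, dividing $\eta$ by their number. We may thus assume that $\alpha_v\le\Lambda$ for all $v$.

Put
$$s=\max\Big\{2,\Big(\frac{n^{3/2}}{\eta m}\Big)^{2/33}\Big\},\qquad N_1=\frac{\sqrt{n/s}}\eta,\qquad K=\sqrt{\frac{sN_1}\Lambda}.$$
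If $K<s^{16}$, use Lemma 6 with $\theta=s^{-16}$, at cost $\tilde O(ms^{16})$. Otherwise use Lemma 7 with $\theta=1/K$, at cost $\tilde O(m+nN_1)$.

In both cases we have a $(\theta,s)$-family with $\theta\le\min\{1/K,s^{-16}\}$. Therefore
$$\frac{|B|\theta^2}{N_1}\le\frac{40\ell^2n}{sN_1^2}=40\ell^2\eta^2,\qquad\frac{ns\theta}{N_1^2}=s^2\theta\eta^2\le\eta^2.$$
So (11) is again at most $\eta^2/2$. The total time is
$$\tilde O(ms^{16}+nN_1)=\tilde O\big(m+m^{1/33}(n^{3/2}/\eta)^{32/33}\big).\qquad∎$$

## 7. Proof of Theorem 1

**The endpoints.** Let $0=\lambda_1<\lambda_2\le\dots\le\lambda_n$ be the eigenvalues of $L$. The matrix-tree theorem says that $n\tau=\prod_{i\ge2}\lambda_i$.

We have $\lambda_n\le2nU$ and $\lambda_2\ge n^{-2}$. For the latter, a unit vector orthogonal to $\mathbf 1$ has two entries that differ by at least $n^{-1/2}$, and we apply Cauchy–Schwarz along a path joining them.

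Put $t_-=\varepsilon/(20n^3)$. Let $t_+$ be the least number of the form $2^jt_-$ that is at least $40n^2U/\varepsilon$. Then
$$
\big|\log\det(L+t_-I)-\log(nt_-\tau)\big|\le\frac\varepsilon{20},\qquad\big|\log\det(L+t_+I)-n\log t_+\big|\le\frac\varepsilon{20}. \tag{14}
$$
It remains to estimate the difference of these two log-determinants.

**Raising the killing in batches.** Put $i^*=\lceil\log_2n\rceil$ and $\beta_i=2^{i-i^*}$ for $0\le i\le i^*$. Give the vertices independent uniform labels in $[0,1)$. Let $V_i$ be the set of vertices with label below $\beta_i$. Put $V_{-1}=\emptyset$ and $B_i=V_i\setminus V_{i-1}$.

Let $\kappa_{i,t}$ equal $t_+$ on $V_{i-1}$, $t$ on $B_i$, and $t_-$ elsewhere. Define
$$f_i(t)=\frac d{dt}\log\det(L+\operatorname{diag}\kappa_{i,t})=\frac{T(\kappa_{i,t},B_i)}t.$$
The stages telescope, so
$$
\log\det(L+t_+I)-\log\det(L+t_-I)=\sum_{i=0}^{i^*}\int_{t_-}^{t_+}f_i(t)\,dt. \tag{15}
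$$

We check that, except with negligible probability, (8) holds for $(\kappa_{i,t},B_i)$ with $\Lambda=10\ell/\beta_i$, for all $i$ and all $t\in[t_-,t_+]$.

For $i=0$ the bound on $D$ is trivial, since $n\le1/\beta_0$. For $i\ge1$, apply Lemma 3 with constant killing $t_-$ and use monotonicity. It shows that each stretch of the walk outside $V_{i-1}$ visits at most $4\ell/\beta_i$ distinct vertices in expectation. Each visit to $V_{i-1}$ kills the walk with probability at least $1/2$, because $t_+\ge\max_x d(x)$. Hence $D(x)\le2+8\ell/\beta_i\le\Lambda$.

Also, a Chernoff bound gives $|B_i|\le2n\beta_i+\ell\le4\ell n\beta_i$. So (8) holds.

**Quadrature.** Let $\gamma_r\ge0$ be the eigenvalues of the Schur complement of $L+\operatorname{diag}\kappa_{i,0}$ onto $B_i$. Then $f_i(t)=\sum_r1/(\gamma_r+t)$.

Split the integrals in (15) into intervals of the form $[u,2u]$. There are $P=O(\ell^2)$ intervals in all. On each of them, the Taylor polynomial of $f_i$ of degree $2q-1$ about $3u/2$ has error at most $n9^{-q}/u$.

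The $q$-point Gauss–Legendre rule integrates this polynomial exactly, and its weights $\omega_j$ are positive and sum to $u$. So its error for $f_i$ is at most $2n9^{-q}$. Taking $q=\ell$ makes the total quadrature error at most $\varepsilon/10$.

**Estimation.** At each quadrature node $t_j$, estimate $T(\kappa_{i,t_j},B_i)$ by Proposition 8 with $\eta=\varepsilon/(100P)$. On each interval, the coefficients $\omega_j/t_j$ of these estimates sum to at most 1. The total estimation error therefore has expected absolute value at most $P\eta=\varepsilon/100$. By Markov's inequality, it exceeds $\varepsilon/4$ with probability at most $1/25$.

Together with (14), this gives $\log\tau$ to within $\varepsilon/2$. There are $\tilde O(1)$ nodes, so the expected time is $\tilde O(\mathcal T(\varepsilon))$.

Stop any run that exceeds 100 times this bound. A run then succeeds with probability at least $0.9$. The median of $O(\log n)$ independent runs succeeds with high probability. ∎

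## 8. Finite precision

Approximate solves affect discrete choices in two places: Lemma 2 and the partition in Proposition 8. Both were analyzed with an error allowance.

Every other solve feeds a sampling table or the value of an estimator. All matrices and their inverses have norm $Z^{O(1)}$, all estimator weights are at most $Z^{O(1)}$, and a run makes $Z^{O(1)}$ draws. Working with $O(\ell)$ bits and solving to negligible error therefore changes each draw by a negligible amount in total variation. It also changes each estimator negligibly.

Step 5 of Lemma 7 normalizes by a total weight that is at least $|\mu_v|$. If $|\mu_v|$ is negligible, the rejection loop is entered with negligible probability. Otherwise the normalization loses only $O(\ell)$ bits.

Rounding the quadrature nodes and weights is harmless, because $|f_i|$ and $|f_i'|$ are at most $Z^{O(1)}$. Matrix products are computed exactly on fixed-point numbers.

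The implemented algorithm can thus be coupled with the analyzed one so that, except with negligible probability, they make the same draws and their outputs differ negligibly.
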